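\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\pr}{pr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
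\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{A local--global principle for lifting Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $p$ odd, we determine which mod $\pi^m$ representations of the absolute Galois group of a global field lift, with finite ramification, to a given $p$-adic ring of integers. Nothing is assumed about the dimension or the image. Apart from the local obstructions there is only a Brauer--Manin obstruction, and the same holds for geometric lifts of odd representations. For lifts of a mod $p$ representation to the Witt vectors, the global obstruction is already visible modulo $p^2$.
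\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a global field with absolute Galois group $G_K$, and let $p$ be a prime different from the characteristic of $K$. Let $E$ be a finite extension of $\Q_p$, with ring of integers $\cO$, uniformizer $\pi$ and residue field $k$. All representations are continuous, and \emph{finitely ramified} means unramified outside a finite set of places.

Khare and Larsen \cite{KL} asked whether every representation of an absolute Galois group over $k$ lifts to $W_2(k)$, or even to $W(k)$. They found mod $p^2$ lifts of three-dimensional representations over $\F_p$, for number fields containing $\mu_{p^2}$. The answer is negative for general fields, by Merkurjev and Scavia \cite{MS}. It is also negative for global fields: for each odd $p$, Scavia \cite{Sca} constructs a mod $p$ representation of $G_\Q$ which lifts to $\Z_p$ at every place but has no global lift modulo $p^2$. In the other direction, Luo proves that mod $p$ representations of local Galois groups always lift to $W(k)$ \cite{Luo1}, and that mod $p$ representations of $G_K$ always have finitely ramified lifts to characteristic zero \cite{Luo2}. In the second theorem the coefficient ring is a highly ramified extension of $W(k)$, chosen during the proof.

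Lifts to a prescribed ring are usually constructed by the method of Ramakrishna \cite{Ram}, as developed in \cite{KLR, HR, FKP1, FKP2}; see \cite{KR, NP} for representations modulo $\pi^m$. The method asks for conditions on the residual representation, such as irreducibility with $p$ large, or the vanishing of certain cohomology groups of its image. By Scavia's examples such conditions cannot just be omitted.

\subsection{Questions}

Fix $n\ge 2$, a representation $\rho_m\colon G_K\to \GL_n(\cO/\pi^m)$, and a character $\nu\colon G_K\to\cO^\times$ lifting $\det\rho_m$.

\begin{quest}\label{q1}
When does $\rho_m$ have a finitely ramified lift to $\GL_n(\cO)$ with determinant $\nu$?
\end{quest}

For a place $v$, let $G_v\subset G_K$ be a decomposition group, and let $\Lift_v$ be the set of lifts of $\rho_m|_{G_v}$ to $\GL_n(\cO)$ with determinant $\nu$. Put $N=\ker(\SL_n(\cO)\to\SL_n(\cO/\pi^m))$. Call a family $(\rho_v)\in\prod_v\Lift_v$ \emph{approximable} if, for every finite set $S$ of places and every $j$, there is a finitely ramified lift $\rho$ of $\rho_m$, with determinant $\nu$ and image containing $N$, such that $\rho|_{G_v}$ is congruent modulo $\pi^j$ to an $N$-conjugate of $\rho_v$ for all $v\in S$.

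\begin{quest}\label{q2}
Which families of local lifts are approximable?
\end{quest}

We answer both questions for all odd $p$.

\subsection{Structure of the paper}

In \S\ref{obstruction} we attach to $(\rho_m,\nu)$ a finite abelian group $\B$. Each element of $\B$ assigns a Brauer class to each local lift, and the sum of the local invariants is a pairing of $\B$ with $\prod_v\Lift_v$. By reciprocity, global lifts are orthogonal to $\B$. Our main result is the converse.

\begin{thmalph}[see Theorem \ref{main} and \S\ref{consequences}]\label{A}
Let $p$ be odd. A family $(\rho_v)\in\prod_v\Lift_v$ is approximable if and only if it is orthogonal to $\B$.
\end{thmalph}

In particular, every representation $G_K\to\GL_n(\cO)$, even an infinitely ramified one, is a uniform limit of finitely ramified representations whose images contain open subgroups of $\SL_n(\cO)$.

For the Witt vectors, the answer to Question \ref{q1} can be stated without mentioning $\B$.

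\begin{thmalph}[see \S\ref{witt}]\label{B}
Let $p$ be odd and $\cO=W(k)$. The following are equivalent, all lifts being taken with determinant $\nu$.
\begin{enumerate}
\item $\rho_m$ lifts to $\GL_n(W(k))$.
\item $\rho_m$ has a finitely ramified lift to $\GL_n(W(k))$ whose image contains $N$.
\item $\rho_m$ has a lift modulo $p^{2m}$ whose restriction to each $G_v$ lifts to $\GL_n(W(k))$.
\end{enumerate}
\end{thmalph}

Thus, for a mod $p$ representation, the mod $p^2$ problem of \cite{KL} contains the whole global difficulty of lifting to $W(k)$. The difficulty disappears over extensions of degree $p$.

\begin{thmalph}[see \S\ref{witt}]\label{C}
Let $\bar\rho\colon G_K\to\GL_n(k)$ be any representation, with $p\nmid 2n$. Let $K'/K$ be any finite separable extension of degree divisible by $p$ which is linearly disjoint from $K(\bar\rho,\mu_{p^\infty})$. Then $\bar\rho|_{G_{K'}}$ has a finitely ramified lift to $\GL_n(W(k))$ whose image contains $\ker(\SL_n(W(k))\to\SL_n(k))$.
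\end{thmalph}

We prove Theorem \ref{main} for any split reductive group $G$ over $\cO$ whose derived group $G'$ is simply connected and almost simple. The determinant is then replaced by the map $G\to G/G'$, and $\SL_n$ by $G'$. Recall that a representation is \emph{geometric} if it is finitely ramified and de Rham above $p$. It is \emph{odd} at a real place if the subspace of $\operatorname{Lie}G'$ fixed by complex conjugation has the dimension of the flag variety.

\begin{thmalph}[see \S\ref{consequences}]\label{D}
Let $p$ be odd, $K$ totally real, and $\rho_m\colon G_K\to G(\cO/\pi^m)$ a representation. Let $(\rho_v)\in\prod_v\Lift_v$. Suppose that $\rho_v$ is odd for $v\mid\infty$. Suppose that for $v\mid p$ it is de Rham with regular Hodge--Tate cocharacters, and is a smooth point of its potentially semistable deformation space. Then $(\rho_v)$ is approximable by geometric lifts if and only if it is orthogonal to $\B$.
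\end{thmalph}

The proofs go from algebra to arithmetic. After some group cohomology in \S\ref{groups}, we construct in \S\ref{primes} cocycles with prescribed behaviour at their own ramified primes. The choice of primes in pairs by a pigeonhole argument goes back to Shafarevich \cite[\S9.5]{NSW}, and is the doubling method of \cite{KLR}. Our version applies to every finite module of odd prime power order.

The main new step is in \S\ref{finite}, where we lift modulo one power of $\pi$ at a time. Each new lift brings new obstructions, which are arithmetic Chern--Simons invariants in the sense of \cite{CKKPY}. We show that each of them either comes from the previous level, where it vanishes by induction, or becomes equidistributed as the lift varies. So they can all be made to vanish at once. This should be compared with the theory of \emph{finite} embedding problems, where the Brauer--Manin obstruction has been studied by P\'al and Schlank \cite{PS}, Harpaz and Wittenberg \cite{HW} and Demeio \cite{Dem}. The idea of controlling an obstruction through its third differences appears in \cite{Dem}, following A.~Smith. We do not use these results, because we need every new ramified prime to admit a local lift to characteristic zero.

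In \S\ref{limit} we pass to characteristic zero by a variant of the relative deformation theory of \cite{FKP1}; a similar count of lengths occurs in \cite[\S10]{Luo2}. In \S\ref{witt} we specialize to the Witt vectors.

\section{Extensions by elementary abelian groups}\label{groups}

From now on $p$ is odd. Write $\mu=\mu_{p^\infty}$ and $M^*=\Hom(M,\mu)$, and let $\chi$ be the cyclotomic character. Every profinite group below acts on $\mu$ through a character. Cochains are continuous and normalized, and inflation is usually omitted from the notation. In this section $Z$ is a finite elementary abelian $p$-group acting trivially on $\mu$.

\begin{lem}\label{descent}
Let $Z$ be normal in a profinite group $H$. Put $H'=H/Z$ and $P=H\times_{H'}H$, with projections $\pr_0,\pr_1$. Let $a\in Z^3(H,\mu)$, and let $\kappa\in C^2(P,\mu)$ vanish on the diagonal and satisfy $d\kappa=\pr_1^*a-\pr_0^*a$. Then
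\[
[\kappa](z,z')=\kappa\bigl((z,1),(1,z')\bigr)-\kappa\bigl((1,z'),(z,1)\bigr)
\]
is biadditive on $Z\times Z$. If $[\kappa]=0$, there are $a'\in Z^3(H',\mu)$ and $\gamma\in C^2(H,\mu)$ such that $a=a'+d\gamma$ and $\kappa-(\pr_1^*\gamma-\pr_0^*\gamma)$ is a coboundary.
\end{lem}

\begin{proof}
Dividing $H$ by a small open normal subgroup, and replacing $\mu$ by its invariants under that subgroup, we may assume $H$ finite. Consider the complex $C^i=C^i(H)\oplus C^i(H)\oplus C^{i-1}(P)$ with
\[
d(a_0,a_1,\kappa)=(da_0,\ da_1,\ \pr_1^*a_1-\pr_0^*a_0-d\kappa).
\]
It computes the cohomology of the double mapping cylinder of $BH\leftarrow BP\to BH$. This space is fibred over $BH'$. The fibre is the join $BZ*BZ$, which is $2$-connected and has $H_3=Z\otimes Z$. Hence
\[
H^3(H',\mu)\to H^3(C)\to\Hom(Z\otimes Z,\mu)
\]
is exact, and the second map sends $(a,a,\kappa)$ to $\pm[\kappa]$. If $[\kappa]=0$, then $(a,a,\kappa)=(a',a',0)+d(\gamma_0,\gamma_1,\varepsilon)$. Restriction to the diagonal shows that $\gamma_1-\gamma_0$ is a coboundary, so we may take $\gamma=\gamma_0$.
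\end{proof}

Suppose that $H$ acts on $Z$. Call $A\in H^3(Z\rtimes H,\mu)$ \emph{additive} if its pullback under the addition map $Z^2\rtimes H\to Z\rtimes H$ is the sum of its pullbacks under the two projections. The projection $z\colon Z\rtimes H\to Z$ is a $1$-cocycle.

\begin{lem}\label{additive}
An additive class has the form $\eta\cup z$ with $\eta\in H^2(H,Z^*)$.
\end{lem}

\begin{proof}
An additive class $A$ vanishes on $H$. It is also odd, meaning that the automorphism $-1$ of $Z$ sends it to $-A$.

The group $H^3(Z,\mu)$ is killed by $p$, so it is a quotient of $H^3(Z,\F_p)=\Lambda^3Z^\vee\oplus(Z^\vee\otimes Z^\vee)$. Its odd part comes from $\Lambda^3Z^\vee$, and is therefore detected by the Pontryagin products $z_1z_2z_3\in H_3(Z,\Z)$. An additive class vanishes on these products. Thus $A|_Z=0$.

Now use the Hochschild--Serre spectral sequence. The image of $A$ in $E_\infty^{1,2}$ is zero, because $-1$ acts trivially on $H^2(Z,\mu)=\Hom(\Lambda^2Z,\mu)$. Its image in $E_\infty^{2,1}$ is that of some $\eta\cup z$. Then $A-\eta\cup z$ is inflated from $H$ and vanishes on $H$, so it is zero.
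\end{proof}

Let $Z$ again be normal in $H$. For $I\subset\{1,\dots,l\}$ define a homomorphism $m_I\colon Z^l\rtimes H\to H$ by $m_I(z_1,\dots,z_l,h)=(\sum_{i\in I}z_i)h$. For $a\in H^3(H,\mu)$ put
\[
D^la=\sum_I(-1)^{l-|I|}m_I^*a\ \in H^3(Z^l\rtimes H,\mu).
\]
For $l\ge1$, the class $D^la$ is additive in $z_l$ if and only if $D^{l+1}a=0$.

\begin{lem}\label{cubic}
We have $D^4a=0$.
\end{lem}

\begin{proof}
Let $\varepsilon_i$ be the endomorphism of $Z^4\rtimes H$ which kills the $i$th copy of $Z$. The class $D^4a$ is in the image of the idempotent $\prod_i(1-\varepsilon_i^*)$. On $H^q(Z^4,\mu)$ this idempotent projects onto the reduced cohomology of the fourfold smash power of $BZ$, which vanishes for $q\le3$. By the Hochschild--Serre spectral sequence it is nilpotent on $H^3(Z^4\rtimes H,\mu)$, hence zero there.
\end{proof}

\section{Auxiliary primes}\label{primes}

The letter $T$ denotes a finite non-empty set of places containing those above $p$ and $\infty$, and $G_T$ is the Galois group of the maximal extension of $K$ unramified outside $T$. The groups $G_K$ and $G_T$ have $p$-cohomological dimension at most $2$. We use Poitou--Tate duality \cite[I, Theorem 4.10]{Mil}, including the description on cochains of the perfect pairing $\Sha^2\times\Sha^1\to\Q/\Z$. Namely, if $o|_{G_v}=d\varepsilon_v$ for each $v$ and $o\cup b=dc$, the pairing of $o$ with $b$ is $\sum_v\inv_v(\varepsilon_v\cup b-c)$.

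\subsection{Local invariants}

Fix a generator of $\Z_p(1)$. For a finite prime $v\nmid p$ of norm $q$, let $\sigma=\sigma_v$ be an arithmetic Frobenius, and let $\tau=\tau_v$ be an element of inertia mapping to this generator. The tame quotient $\Z_p(1)\rtimes\widehat{\Z}$ of $G_v$ has the relation $\sigma\tau=\tau^q\sigma$. The generator identifies the abelian group $\mu$ with $\Q_p/\Z_p$. We choose the sign of this identification so that, for a $\mu$-valued $2$-cocycle $f$ on the tame quotient,
\[
q\inv_v(f)=f(\tau^q,\sigma)-f(\sigma,\tau)+\sum_{i=1}^{q-1}f(\tau^i,\tau).
\]
We need two cases. If $M$ is finite and unramified, and $x,b$ are cocycles with values in $M,M^*$, then
\begin{equation}\label{cup}
\inv_v(x\cup b)=\langle x(\tau),b(\sigma)\rangle-\langle x(\sigma),b(\tau)\rangle .
\end{equation}
If $f$ is pulled back from a fixed cocycle on a finite abelian $p$-group, and $q$ is close enough to $1$ in $\Z_p$, then
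\begin{equation}\label{commutator}
\inv_v(f)=f(\tau,\sigma)-f(\sigma,\tau).
\end{equation}

\subsection{Prescribing Frobenius at ramified primes}

\begin{prop}\label{doubling}
Let $M$ be a finite $G_K$-module killed by $p^r$. Let $\Omega/K$ be a finite Galois extension, unramified outside $T$, which splits $M$ and contains $\mu_{p^r}$. Suppose given classes $x_v\in H^1(G_v,M)$ for $v\in T$, and finitely many triples $(g_i,e_i,y_i)\in\Gal(\Omega/K)\times M\times M$ with $g_ie_i=\chi(g_i)e_i$. Assume that:
\begin{enumerate}
\item[(a)] $\sum_{v\in T}\inv_v(x_v\cup b)+\sum_i\langle e_i,b(g_i)\rangle=0$ for all $b\in H^1(\Gal(\Omega/K),M^*)$;
\item[(b)] $\sum_{v\in T}\inv_v\varphi(x_v\cup x_v)+2\sum_i\varphi(e_i,y_i)=0$ for all equivariant alternating pairings $\varphi\colon M\times M\to\mu$;
\item[(c)] the $e_i$ generate $M$ as a $G_K$-module.
\end{enumerate}
Then there are disjoint finite sets $Q_i$ of primes outside $T$, and a class $x\in H^1(G_K,M)$ unramified outside $T\cup\bigcup_iQ_i$, with the following properties. At $v\in T$ the class $x$ restricts to $x_v$. At $v\in Q_i$, a suitable $\sigma_v$ maps to $g_i$, and $x$ restricts to the class of the cocycle
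\[
\sigma_v\mapsto y_i,\qquad \tau_v\mapsto n_ve_i,
\]
where $n_v\in\Z_p$ and $\sum_{v\in Q_i}n_v=1$.
\end{prop}

\begin{proof}
Enlarge $T$, with $x_v=0$ at the added primes, until every class in $H^1(G_T,M)$ which is trivial at the places of $T$ is trivial at all places. For a finite set $Q$ of primes, let $\Omega_Q$ be the maximal abelian extension of $\Omega$ of exponent dividing $p^r$ unramified outside $T\cup Q$. It is finite over $K$, and all cocycles on $G_{T\cup Q}$ with values in $M$ or $M^*$ factor through $\Gal(\Omega_Q/K)$.

Lift the $g_i$ to $\Gal(\Omega_\emptyset/K)$. The left side of (a) becomes a functional on $H^1(G_T,M^*)$ which vanishes on $H^1(\Gal(\Omega/K),M^*)$. By (c), this subgroup is the common kernel of the functionals $b\mapsto\langle e_i,b(h)\rangle$ with $h\in\Gal(\Omega_\emptyset/\Omega)$. So, after adjoining pairs of triples $(hg_i,e_i,y_i)$ and $(g_i,-e_i,y_i)$, we may assume that (a) holds on all of $H^1(G_T,M^*)$. This does not affect (b). It now suffices to find two primes for each triple, each with $n_v=1/2$.

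A \emph{block} is a family $Q=(v_i)$ of distinct primes outside $T$, with Frobenius elements $\sigma_i$ that map to the $g_i$ in $\Gal(\Omega_\emptyset/K)$. By Poitou--Tate duality and \eqref{cup}, there is a cocycle $x^Q$ on $G_{T\cup Q}$ with classes $x_v$ at $T$ and with $x^Q(\tau_i)=e_i$. By our choice of $T$, these conditions determine its class at every place. Put $z_i=x^Q(\sigma_i)$ and $w_i=2(y_i-z_i)$. Reciprocity for $\varphi(x^Q\cup x^Q)$ and (b) give
\begin{equation}\label{symm}
\sum_i\varphi(e_i,w_i)=0\quad\text{for all $\varphi$ as in (b).}
\end{equation}

Give $R=(\Z/p^r)[\Gal(\Omega/K)]$ the involution $\bar g=\chi(g)g^{-1}$. We claim that there are $\lambda_{ij}\in R$ with
\[
\bar\lambda_{ij}=\lambda_{ji},\qquad \sum_j\lambda_{ij}e_j=w_i .
\]
By duality, it suffices to show that if a tuple $(f_i)$ of elements of $M^*$ annihilates $(\sum_j\lambda_{ij}e_j)_i$ for all Hermitian matrices $(\lambda_{ij})$, then it annihilates $(w_i)$. Such a tuple satisfies $\langle ge_j,f_i\rangle=-\langle e_i,gf_j\rangle$ for all $g,i,j$. Hence $\langle\sum r_ie_i,\sum r'_if_i\rangle$ is antisymmetric in the tuples $(r_i),(r_i')$ of elements of $R$. By (c), it defines an equivariant alternating pairing $\varphi$ on $M$ with $\varphi(\cdot,e_i)=f_i$. The claim follows from \eqref{symm}.

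Put $h_i=\sum_j\lambda_{ij}\tau_j$ in the $R$-module $\Gal(\Omega_Q/\Omega)$. Say that a block $Q'$, disjoint from $Q$, is \emph{adapted} to $Q$ if each $\sigma_i'$ acts on $\Omega_Q$ as $h_i\sigma_i$. In that case
\begin{equation}\label{cross}
x^Q(\sigma_i')=w_i+z_i=2y_i-z_i .
\end{equation}
Also, for $b\in H^1(G_{T\cup Q},M^*)$ we have $\sum_i\langle e_i,b(h_i)\rangle=\sum_j\langle w_j,b(\tau_j)\rangle$, since the matrix is Hermitian. Adding this to the reciprocity law for $x^Q\cup b$ gives
\[
\sum_{v\in T}\inv_v(x_v\cup b)-\sum_j\langle 2y_j-z_j,b(\tau_j)\rangle+\sum_i\langle e_i,b(\sigma_i')\rangle=0 .
\]
By Poitou--Tate duality, some class satisfying the conditions that define $x^{Q'}$ restricts at each $v_j$ to the unramified class $\sigma_j\mapsto 2y_j-z_j$. Hence $x^{Q'}$ does too. If $z_i'=z_i$ for all $i$, this and \eqref{cross} show that $x=\frac12(x^Q+x^{Q'})$ has the required properties.

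Finally, given disjoint blocks $Q^1,\dots,Q^l$, there is a block adapted to all of them. Indeed, $\Gal(\Omega_{Q^a}/\Omega_\emptyset)$ is generated by the inertia groups above $Q^a$, and these act trivially on $\Omega_{Q^{a'}}$ for $a'\ne a$. So the conditions on Frobenius are compatible, and Chebotarev's theorem applies. We obtain an infinite sequence of blocks, each adapted to its predecessors. Two of them have the same tuple $(z_i)$.
\end{proof}

\subsection{A pairing in degree three}\label{pairing}

Let $Z$ be a finite $\F_p[G_K]$-module, spanned over $\F_p$ by elements $e_i$. Let $f\colon G_K\to H$ be a surjection, unramified outside $T$, through which $G_K$ acts on $Z$ and on $\mu$. Let $V$ be an open normal subgroup of $H$ acting trivially on $Z$ and $\mu_p$. Call $z\in Z^1(G_K,Z)$ \emph{auxiliary} if:
\begin{itemize}
\item $z(\ker f)=Z$, and $z$ vanishes on $G_v$ for $v\in T$;
\item at every prime $v$ where $z$ is ramified, $f(\sigma_v)\in V$, $z(\sigma_v)=0$, and $z(\tau_v)$ is a multiple of some $e_i$.
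\end{itemize}
When choosing $z$, we allow the groups $G_v$, $v\in T$, to be replaced by conjugates under $\ker f$. It is then enough that $z|_{G_v}$ be a coboundary: if it is the coboundary of $z(g)$, with $g\in\ker f$, then $z$ vanishes on $gG_vg^{-1}$. So auxiliary cocycles exist, by Proposition \ref{doubling} with $x_v=0$ and the triples $(1,e_i,0)$.

Let $\eta\in Z^2(H/V,Z^*)$, and let $T'$ consist of $T$ and the ramified primes of $z$. Choose $c\in C^2(G_{T'},\mu)$ with $dc=\eta\cup z$. It is a cocycle on $G_v$ for $v\in T'$, and we put
\[
\Pi(\eta,z)=\sum_{v\in T'}\inv_v(c).
\]
This does not depend on $c$. By the usual homotopy for inner automorphisms,
\begin{equation}\label{homotopy}
\text{conjugating $G_v$ by $g\in\ker f$ changes $c|_{G_v}$ by $-\eta\cup z(g)$,}
\end{equation}
up to a coboundary.

\begin{lem}\label{linear}
If the class of $\eta$ in $H^2(H,Z^*)$ is non-zero, there is an auxiliary $z$ with $\Pi(\eta,z)\ne0$.
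\end{lem}

\begin{proof}
Suppose first that $\eta$ is non-trivial at some $v\in T$. By local duality, $\inv_v(\eta\cup z_0)\neq0$ for some $z_0\in Z^{G_v}$. Take any auxiliary $z$, and conjugate $G_v$ by an element $g\in\ker f$ with $z(g)=z_0$. Then $z$ remains auxiliary, and $\Pi(\eta,z)$ changes by \eqref{homotopy}. One of the two values is non-zero.

Suppose next that $\eta|_{G_v}=d\xi_v$ for all $v\in T$, but that $\eta\neq0$ in $H^2(G_T,Z^*)$. Some $z'\in\Sha^1(G_T,Z)$ pairs non-trivially with $\eta$. Choose an auxiliary $z$ whose ramified primes split in the field cut out by $z'$. Then $z+z'$ is also auxiliary, for other choices of the $G_v$. We may write the term at $v\in T$ of $\Pi(\eta,z)$ as $\inv_v(c-\xi_v\cup z)$, and by \eqref{homotopy} this expression is unchanged when $G_v$ is conjugated under $\ker f$. Hence $\Pi(\eta,z)-\Pi(\eta,z+z')$ is the Poitou--Tate pairing of $\eta$ and $z'$, which is non-zero.

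Suppose finally that $\eta=d\xi$ on $G_T$. Let $\Omega_1$ be the fixed field of $f^{-1}(V)$. Choose a finite Galois extension $\Omega\supset\Omega_1$ of $K$, unramified outside $T$, such that $\xi$ factors through $\Gal(\Omega/K)$. On $\Gal(\Omega/\Omega_1)$ the cochain $\xi$ is a homomorphism. It is not the restriction of a cocycle $b$ on $\Gal(\Omega/K)$, for then $\xi-b$ would factor through $H/V$ and $\eta$ would be a coboundary there. By duality there are $g_i\in\Gal(\Omega/\Omega_1)$ such that $\sum\langle e_i,b(g_i)\rangle=0$ for all such cocycles $b$, while $\sum\langle e_i,\xi(g_i)\rangle\ne0$. Proposition \ref{doubling}, with the triples $(g_i,e_i,0)$, gives an auxiliary $z$. Taking $c=\xi\cup z$ and using \eqref{cup}, we get $\Pi(\eta,z)=-\sum\langle e_i,\xi(g_i)\rangle\neq 0$.
\end{proof}

\section{The obstruction}\label{obstruction}

Let $G$ be a split reductive group over $\cO$ whose derived group $G'$ is simply connected and almost simple, and put $\g=\operatorname{Lie}G'$. Fix $\rho_m\colon G_K\to G(\cO/\pi^m)$ and a homomorphism $\nu\colon G_K\to(G/G')(\cO)$ compatible with it. By class field theory $\nu$ is finitely ramified.

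Let $\Delta$ be the image of $(\rho_m,\nu,\chi)$. Let $\Gamma\subset G(\cO)\times\Delta$ consist of the pairs $(g,\delta)$ such that $g$ maps to $\rho_m(\delta)$ and to $\nu(\delta)$. For $j\ge m$ put
\[
N_j=\ker\bigl(G'(\cO)\to G'(\cO/\pi^j)\bigr),\qquad \Gamma_j=\Gamma/N_j,\qquad N=N_m .
\]
Then $\Gamma_m=\Delta$, and lifts of $\rho_m$ with multiplier $\nu$ are the same as lifts of $G_K\to\Delta$ to $\Gamma$. The same holds locally, which defines $\Lift_v$. A \emph{solution of level $j$} is a lift $s\colon G_K\to\Gamma_j$ of $G_K\to\Delta$. It is finitely ramified.

The centre of $G(\cO)$ maps to $(G/G')(\cO)$ by a local isomorphism. So $\Gamma$ has an open subgroup $N\times\Delta^0$, with $\Delta^0$ central and pro-$p$. We regard $\Delta^0$ as an open central subgroup of each $\Gamma_j$. Fix $\delta_0\in\Delta^0$ with $\chi(\delta_0)\neq1$.

Define
\[
\Br_j=\frac{\{(a,\beta): a\in Z^3(\Gamma_j,\mu),\ \beta\in C^2(\Gamma,\mu),\ d\beta=a\}}{\{(d\gamma,\gamma+d\varepsilon):\gamma\in C^2(\Gamma_j,\mu),\ \varepsilon\in C^1(\Gamma,\mu)\}} .
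\]
There is an exact sequence $H^2(\Gamma,\mu)\to\Br_j\to H^3(\Gamma_j,\mu)$. The outer groups are cofinitely generated, since $\Gamma$ and $\Gamma_j$ are compact $p$-adic Lie groups. They are killed by $\chi(\delta_0)-1$, since $\delta_0$ is central. Thus $\Br_j$ is finite.

Let $s$ be a solution of level $j$, and let $\omega=[a,\beta]\in\Br_j$. Choose $c\in C^2(G_K,\mu)$ with $dc=s^*a$. Then $\beta-c$ is a $2$-cocycle on $\Gamma\times_{\Gamma_j}G_K$. A lift $\rho_v\colon G_v\to\Gamma$ of $s|_{G_v}$ therefore has a \emph{local term} $\inv_v(\rho_v^*\beta-c)$, which is a locally constant function of $\rho_v$. It is unchanged if we conjugate $\rho_v$ by $N_j$, or $G_v$ by $\ker s$, because these are inner automorphisms of the fibre product. It is the same for all unramified lifts at $v$, because $H^2(\widehat\Z,\mu)=0$, and this value is zero for almost all $v$.

An \emph{adelic lift} of $s$ is a family of such $\rho_v$, almost all unramified. It defines a homomorphism
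\[
\theta_s\colon\Br_j\to\Q_p/\Z_p,\qquad\theta_s(\omega)=\sum_v\inv_v(\rho_v^*\beta-c),
\]
which by reciprocity does not depend on the choice of $c$.

\begin{defn}\label{defB}
Let $\B\subset\Br_m$ consist of those $\omega$ whose local term vanishes on all of $\Lift_v$ for almost all $v$. A family $(\rho_v)\in\prod_v\Lift_v$ is \emph{orthogonal to $\B$} if the sum of its local terms is zero for every $\omega\in\B$.
\end{defn}

\begin{lem}\label{necessary}
The restrictions of a global lift, finitely ramified or not, form a family orthogonal to $\B$. So does every approximable family.
\end{lem}

\begin{proof}
The first assertion is reciprocity for the class of $\rho^*\beta-c$ in $H^2(G_K,\mu)$. The second follows because only finitely many places contribute, and the local terms are locally constant.
\end{proof}

The next argument is that of Harari's formal lemma \cite{Har}.

\begin{lem}\label{formal}
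Let $(\rho_v)$ be orthogonal to $\B$, and let $S$ be finite. Then $G_K\to\Delta$ has an adelic lift, with components $\rho_v$ for $v\in S$, for which $\theta$ vanishes on all of $\Br_m$.
\end{lem}

\begin{proof}
We may take $\rho_v$ unramified outside a large finite set, without changing the sum for any $\omega\in\B$. Replacing an unramified component by another lift adds a functional to $\theta$. Consider the functionals that arise in this way at infinitely many primes. As $\Br_m$ is finite, their common kernel is $\B$. Hence $-\theta$ is a sum of them, and we can realize the summands at distinct primes outside $S$.
\end{proof}

\section{Lifting modulo powers of \texorpdfstring{$\pi$}{pi}}\label{finite}

\begin{prop}\label{step}
Let $s'$ be a surjective solution of level $j$, with an adelic lift $(\rho_v)$ such that $\theta_{s'}=0$. Let $S$ be finite. Then $s'$ lifts to a surjective solution $s$ of level $j+1$ which has an adelic lift with $\theta_s=0$, whose components at $v\in S$ are $N_j$-conjugate to the $\rho_v$.
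\end{prop}

The proof takes up this section. Put $H=\Gamma_{j+1}$ and $Z=N_j/N_{j+1}\cong\g\otimes k$. Since $G'$ is simply connected, $Z$ is spanned by conjugates of root vectors. Choose finitely many $u_i\in N_j$, each conjugate under $G'(\cO)$ to an element of a root group, whose images $e_i$ span $Z$ over $\F_p$. The corresponding conjugates $\lambda_i$ of coroots satisfy $\lambda_i(t)u_i\lambda_i(t)^{-1}=u_i^{t^2}$ for $t\in\Z_p^\times$.

Below, $V$ denotes a sufficiently small open subgroup of $\Delta^0$. Suppose that $s'$ is unramified at $v$ and that $s'(\sigma_v)=\delta\in V$. For $n\in\Z_p$, the \emph{standard lift} $\rho_v^{i,n}$ of $s'|_{G_v}$ is given by
\[
\sigma_v\mapsto\delta\,\lambda_i\bigl(\chi(\delta)^{1/2}\bigr),\qquad\tau_v\mapsto u_i^n,
\]
where the square root is the one close to $1$.

\subsection{A first lift}

Let $o\in Z^2(\Gamma_j,Z)$ represent the extension $H\to\Gamma_j$, and write $o=d\varepsilon$ on $H$. The class of $o$ in $H^2(G_K,Z)$ is locally trivial, because of the $\rho_v$. By Chebotarev's theorem, every $b\in\Sha^1(G_K,Z^*)$ is inflated from $\Gamma_j$. The pairing of $o$ with $b$ is then $\theta_{s'}[o\cup b,\varepsilon\cup b]=0$. Hence $s'$ lifts to a solution $s_0$ of level $j+1$. Multiplying by an auxiliary cocycle, we may assume that $s_0$ is surjective.

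\subsection{Matching the local lifts}

Consider the abelian group of triples $(a,\beta,\kappa)$, where $(a,\beta)$ represents an element of $\Br_{j+1}$ and $\kappa$ is as in Lemma \ref{descent}. Choose $c$ with $dc=s_0^*a$. For any adelic lift $(\rho_v)$ of $s'$, put
\[
\Theta(a,\beta,\kappa)=\sum_v\inv_v\bigl(\rho_v^*\beta-(s_0,\rho_v)^*\kappa-c\bigr).
\]
This is again the evaluation of a class in $H^2(\Gamma\times_{\Gamma_j}G_K,\mu)$, so its local terms have the invariance properties noted in \S\ref{obstruction}. It has three further properties.

\begin{enumerate}
\item[(i)] \emph{If the $\rho_v$ lift a solution $s$ of level $j+1$, then $\Theta(a,\beta,\kappa)=\theta_s[a,\beta]$.} Indeed, $c+(s_0,s)^*\kappa$ has coboundary $s^*a$.

\item[(ii)] \emph{If $[\kappa]=0$, then $\Theta(a,\beta,\kappa)$ is a value of $\theta_{s'}$.} In the notation of Lemma \ref{descent}, it equals $\theta_{s'}[a',\beta-\gamma]$.

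\item[(iii)] \emph{Suppose that $s_0$ is unramified at $v$ and that $s_0(\sigma_v)\in zV$, where $z\in Z$ and $V$ is small in terms of the triple. Then replacing an unramified lift at $v$ by $\rho_v^{i,n}$ adds $n[\kappa](z,e_i)$ to $\Theta$.} To see this, take $\rho_v^{i,0}$ as the unramified lift. On $\langle z\rangle\times\overline{\langle u_i\rangle}\subset H\times_{\Gamma_j}\Gamma$, the difference between $\beta-\kappa$ and its pullback under the projection to $\langle z\rangle\times1$ is a cocycle. Now apply \eqref{commutator}.
\end{enumerate}

Return to the given adelic lift. By (ii), $\Theta$ depends only on $[\kappa]\in\Hom(Z\otimes Z,\mu)$. By duality there are $z_i\in Z$ such that
\begin{equation}\label{tensor}
\Theta(a,\beta,\kappa)+\sum_i[\kappa](z_i,e_i)=0\quad\text{for all triples.}
\end{equation}

Let $T$ contain $S$ and all places where $s_0$ or $\rho_v$ is ramified. For $v\in T$, let $x_v\in H^1(G_v,Z)$ be the class of $\rho_vs_0^{-1}$ modulo $N_{j+1}$. Let $\Omega$ be the fixed field of $s_0^{-1}(V)$. We apply Proposition \ref{doubling} to the triples $(z_i,e_i,-z_i)$.

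To check its hypotheses, let $\mathbf x\colon H\times_{\Gamma_j}H\to Z$ be the cocycle $(h_0,h_1)\mapsto h_1h_0^{-1}$. For $b\in Z^1(H,Z^*)$ and $\kappa=\mathbf x\cup\pr_0^*b$, we have $[\kappa](z,e)=-\langle e,b(z)\rangle$. So \eqref{tensor} for $(0,0,\kappa)$ is condition (a). For $\kappa=\varphi(\mathbf x\cup\mathbf x)$ we have $[\kappa](z,e)=2\varphi(e,z)$, and \eqref{tensor} is condition (b). Condition (c) is clear.

Let $x$ represent the resulting class, and put $s=xs_0$. This solution is surjective, since its values on the $\tau_v$ span $Z$. Give it the following adelic lift: a suitable $N_j$-conjugate of $\rho_v$ at $v\in T$, the standard lift $\rho_v^{i,n_v}$ at $v\in Q_i$, and unramified lifts elsewhere. Let
\[
\Br^0=\{[a,\beta]\in\Br_{j+1}:D^1a=0\}.
\]
As $H\times_{\Gamma_j}H\cong Z\rtimes H$, each of the finitely many elements of $\Br^0$ extends to a triple. Choose $V$ small for these triples. Then (i), (iii) and \eqref{tensor} show that $\theta_s$ vanishes on $\Br^0$.

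\subsection{Varying the solution}

It remains to deal with the elements of $\Br_{j+1}$ outside $\Br^0$. Enlarge $T$ to contain the $Q_i$, and let $J$ be a large integer.

We shall choose auxiliary cocycles $x_1,\dots,x_J$ and then $y_1,\dots,y_{J'}$, one after another. At each stage, the surjection $f$ of \S\ref{pairing} is the one formed by $s$ and the cocycles already chosen, with target a power of $Z$ semidirect $H$, and $T$ includes the ramified primes of these cocycles. Thus each cocycle vanishes on the decomposition groups at the original $T$ and at the ramified primes of all the others. The changes of decomposition group do not affect $\theta_s$. By \eqref{homotopy}, they do not affect the values of $\Pi$ at earlier cocycles either.

For $t\in\F_p^J$ and $w\in\F_p^{J'}$, consider the surjective solution
\[
s_{t,w}=\Bigl(\sum t_lx_l+\sum w_ly_l\Bigr)s .
\]
Give it the same local lifts as $s$ at the original $T$, and standard lifts at the ramified primes of the cocycles, with exponents in $\{0,\dots,p-1\}$. Take unramified lifts elsewhere. Put $F_\omega(t,w)=\theta_{s_{t,w}}(\omega)$. For $\omega\in\Br^0$ we have $F_\omega=0$, by (i) and (iii) with $s$ in place of $s_0$ and with $z=0$.

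\begin{lem}\label{bias}
The cocycles can be chosen so that, for all $\omega\in\Br_{j+1}\setminus\Br^0$,
\[
\Bigl|\,\mathbb E_{t,w}\exp\bigl(2\pi i F_\omega(t,w)\bigr)\Bigr|\le\bigl((p+1)p^{-J}\bigr)^{1/4},
\]
where $\mathbb E$ denotes the average.
\end{lem}

\begin{proof}
Choose $x_1,\dots,x_J$ arbitrarily, and put $H_1=Z^J\rtimes H$. Let $\omega=[a,\beta]\notin\Br^0$. Let $l$ be maximal with $D^la\ne0$. By Lemma \ref{cubic}, $1\le l\le3$. For $h=(h_1,\dots,h_{l-1})\in(\F_p^J)^{l-1}$, write $\nabla_h$ for the iterated difference in the variable $t$ with steps $h_1,\dots,h_{l-1}$.

Let $a_t$ be the cocycle on $Z\rtimes H_1$ obtained by pulling back $a$ along the two homomorphisms
\[
(z,x,g)\mapsto(z+t\cdot x)g,\qquad (z,x,g)\mapsto(t\cdot x)g
\]
and subtracting the second from the first. Then $\nabla_ha_t$ is the pullback of $D^la$ along
\[
Z\rtimes H_1\to Z^l\rtimes H,\qquad(z,x,g)\mapsto\bigl(h_1\cdot x,\dots,h_{l-1}\cdot x,\ z,\ (t\cdot x)g\bigr).
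\]
Suppose that $h_1,\dots,h_{l-1}$ are linearly independent. Then this map is a split surjection, so the class of $\nabla_ha_t$ is non-zero. It is additive, by the maximality of $l$. By Lemma \ref{additive},
\[
\nabla_ha_t=\eta\cup z+d\gamma
\]
with $\eta\neq0$ in $H^2(H_1,Z^*)$. We may assume that $\gamma$ vanishes on $H_1$.

There are finitely many such $(\omega,t,h)$. Choose $V$ small for all the corresponding cochains $\eta,\gamma,\beta$. For each $(\omega,t,h)$, Lemma \ref{linear} lets us choose one of the cocycles $y$ so that $\Pi(\eta,y)\ne0$. The lemma applies because the target of $f$ retracts onto $H_1$, so that $\eta$ remains non-zero on it. We claim that
\begin{equation}\label{difference}
\nabla_hF_\omega(t,w)-\nabla_hF_\omega(t,0)=-\sum_{l'}w_{l'}\,\Pi(\eta,y_{l'}).
\end{equation}

Put $y=\sum w_{l'}y_{l'}$. Choose $c$, unramified outside the primes used so far, with $dc=\eta\cup y$. The left side of \eqref{difference} is an alternating sum of values of $\theta$. Up to a global cocycle, the corresponding alternating sum of global cochains is $c+\gamma$. So the left side is the sum over $v$ of the invariants of
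\[
(\text{an alternating sum of pullbacks of }\beta)-\gamma-c .
\]
At the original places of $T$ and the ramified primes of $x_1,\dots,x_J$, the pullbacks of $\beta$ cancel and $\gamma$ vanishes. At a ramified prime of some $y_{l'}$, the terms other than $c$ form a cocycle pulled back from a finite quotient of some $\overline{\langle u_i\rangle}$, in which $\sigma_v$ is trivial. Its invariant is zero by \eqref{commutator}. At the remaining places everything is unramified. Only the invariants of $-c$ survive, which proves \eqref{difference}.

The right side of \eqref{difference} is a non-zero linear form in $w$. So the average over $w$ of $\exp(2\pi i\nabla_hF_\omega(t,w))$ is zero whenever the $h_i$ are independent. By $l-1$ applications of the Cauchy--Schwarz inequality,
\[
\bigl|\mathbb E_{t,w}\exp(2\pi iF_\omega)\bigr|^{2^{l-1}}\le\bigl|\mathbb E_{t,h,w}\exp(2\pi i\nabla_hF_\omega)\bigr| .
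\]
The right side is at most the proportion of dependent tuples $h$, which is at most $(p+1)p^{-J}$.
\end{proof}

The proportion of pairs $(t,w)$ with $\theta_{s_{t,w}}=0$ is
\[
\frac1{|\Br_{j+1}|}\sum_{\omega\in\Br_{j+1}}\mathbb E_{t,w}\exp(2\pi iF_\omega).
\]
The terms with $\omega\in\Br^0$ equal $1$, and the others tend to $0$ as $J$ grows. So the proportion is positive for large $J$. This proves Proposition \ref{step}. \qed

\section{Lifting with finite ramification}\label{limit}

\subsection{Local conditions}

The elements of $\Lift_v$ all factor through a topologically finitely generated quotient of $G_v$. Fix $\rho_v\in\Lift_v$. Evaluating $\rho\rho_v^{-1}$ on generators embeds $\Lift_v$ in a power of $G'(E)$. A \emph{local condition} through $\rho_v$ is a subset $\cX_v\subset\Lift_v$ which is a closed $E$-analytic submanifold of a compact open neighbourhood of $\rho_v$, contains $\rho_v$, and is stable under conjugation by some $N_j$. Its tangent space at $\rho_v$ lies in $Z^1(G_v,\g_E)$. Let $\cZ_v$ be the lattice of $\g$-valued cocycles in it. This lattice is saturated and contains the coboundaries.

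\begin{lem}\label{hensel}
For each $r$ there is an $M_0$ with the following property. Let $\rho\in\cX_v$ be congruent to $\rho_v$ modulo $N_{M_0}$, let $M\ge M_0$, and let $z\in\cZ_v$. Then some point of $\cX_v$ is congruent to $(1+\pi^Mz)\rho$ modulo $N_{M+r}$. In an analytic family of submanifolds, the same $M_0$ and the same $\cZ_v/\pi^r$ serve for all nearby members.
\end{lem}

\begin{proof}
Use logarithmic coordinates in which $\cZ_v$ is a coordinate summand. The manifold is locally the graph of an analytic function $F$ with $F'(0)=0$. On a small ball $|F(x+h)-F(x)|\le|\pi^r h|$, uniformly for parameters near the given one.
\end{proof}

We use three kinds of local conditions away from $p$.

For $v\mid\infty$ we take the conjugates of $\rho_v$. They form a manifold of dimension $\dim\g-\dim\g^{G_v}$.

For $v\nmid p\infty$ and any $\rho_v$, we may take the nearby lifts whose restriction to inertia is conjugate to that of $\rho_v$. Let $C\subset G'_E$ be the centralizer of the image of inertia. These lifts form an open set in a smooth variety fibred over $G'/C$, whose fibres, the choices of Frobenius, are torsors under $C$. The dimension is $\dim\g$.

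The third kind is Ramakrishna's condition. Fix a split maximal torus of $G$ and a root $\alpha$, with root group $x_\alpha$ and root space $\g_\alpha$. Call $t\in\Gamma$ \emph{special} if its component in $G$ lies in the torus and $\alpha(t)=\chi(t)$. The element $\delta\,\alpha^\vee(\chi(\delta)^{1/2})$ is special for small $\delta\in\Delta^0$. Multiplying one of these, with $\chi(\delta)\neq1$, by a general element of $\ker\alpha\cap N$, we obtain a special element $\gamma_0$ which is regular. At a prime $v$, consider the lifts for which the images of $(\sigma_v,\tau_v)$ are close to $(\gamma_0,1)$ and are conjugate, by an element close to $1$, to a pair $(t,x_\alpha(y))$ with $t$ special. Since $\gamma_0$ is regular, they form a manifold of dimension $\dim\g$, which varies analytically with the image of $\sigma_v$ in $\Delta$. We call this the \emph{special condition}.

Let $\ell\colon\g\to\cO$ be a surjective linear form which kills the root spaces and is proportional to $d\alpha$ on the torus. At $(\gamma_0,1)$ the tangent lattice of the special condition is
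\begin{equation}\label{tangent}
\{z:\ \ell(z(\sigma_v))=0,\ \ z(\tau_v)\in\g_\alpha\}.
\end{equation}
The constant $M_0$ of Lemma \ref{hensel} can be chosen uniformly for all special conditions. If a solution is unramified at $v$ and sends $\sigma_v$ into $\gamma_0V$, with $V\subset\Delta^0$ small, it has an unramified local lift satisfying the special condition.

\subsection{The lifting theorem}

\begin{thm}\label{main}
Let $(\rho_v)\in\prod_v\Lift_v$ be orthogonal to $\B$. For $v\mid p$, let $\cX_v$ be a local condition through $\rho_v$, and suppose that
\begin{equation}\label{balance}
\sum_{v\mid p}(\dim\cX_v-\dim\g)\ \ge\ \sum_{v\mid\infty}\dim\g^{G_v}.
\end{equation}
Let $S$ be a finite set of places containing those above $p$, and let $j\ge m$. Then there is a surjective, finitely ramified lift $\rho\colon G_K\to\Gamma$ such that for each $v\in S$ some $N$-conjugate of $\rho|_{G_v}$ is congruent to $\rho_v$ modulo $N_j$, and lies in $\cX_v$ if $v\mid p$.
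\end{thm}

For a function field, \eqref{balance} is an empty condition.

\begin{proof}
Write $A=\g/\pi^r$. For $M\ge r$ we identify it with $N_M/N_{M+r}$. Call a quantity \emph{bounded} if it has a bound depending only on $\Gamma$ and the choices above, and not on $r$ or on any set of primes. There is a bounded integer $C$ such that:
\begin{itemize}
\item $\chi(\delta_0)-1$ divides $\pi^C$;
\item $\pi^C$ kills $H^i(\Gamma,A)$ and $H^i(\Gamma,A^*)$ for $i=0,1$;
\item the $\Gamma$-translates of $\g_\alpha$ span a lattice containing $\pi^C\g$, and those of $\ell$ span a lattice containing $\pi^C\g^\vee$.
\end{itemize}
For $A^*$ the second assertion holds because $\delta_0$ is central. For $A$ it holds because $H^i(N,\g_E)=0$ for $i=0,1$ and the groups $H^i(\Gamma,\g)$ are finitely generated \cite[Chapter V]{Laz}. The third holds because $\g_E$ is irreducible. A further bounded integer $C'$ will appear in Step 2. Fix $r>\max(3C,2C')$.

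Choose $M_1$ much larger than $r$ and than the constant $M_0$ of the special condition. Choose it so that $N_{M_1}$ lies in the Frattini subgroup of $N\times\Delta^0$. Then a solution of level at least $M_1$ which agrees with a surjective one modulo this Frattini subgroup is surjective; taking $M_1$ large, this will apply to all solutions below. Lemma \ref{formal} and Proposition \ref{step} give a surjective solution of level $M_1$ with an adelic lift. After conjugating the $\rho_v$ and the $\cX_v$, we may assume that its components at $S$ are the $\rho_v$. Let $T_1$ contain $S$ and all places where the adelic lift is ramified. At the places of $T_1$ not above $p$, impose the local conditions of the first two kinds.

We use the following observation twice. Let $s$ be a surjective solution of level $M\ge M_1$ with an adelic lift. The obstruction to lifting $s$ to level $M+r$ lies in $\Sha^2(G_K,A)$. This group is dual to $\Sha^1(G_K,A^*)\subset H^1(\Gamma,A^*)$, so it is killed by $\pi^C$. Now $\pi^C$ times the obstruction is the obstruction to lifting $s\bmod N_{M-C}$ to level $M-C+r$. So such a lift $s_0$ exists. The local lifts differ from $s_0$ by classes $x_v\in H^1(G_v,A)$. For $0\le u\le r$, it follows that
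\begin{equation}\label{shift}
\text{at level $M-C-u+r$, the local lifts differ from $s_0$ by $\pi^ux_v$,}
\end{equation}
where now $A=N_{M-C-u}/N_{M-C-u+r}$.

\smallskip
\emph{Step 1: raising the level.} Take $u=2C$ in \eqref{shift}. Let $A^\flat\subset A$ be the submodule generated by $\g_\alpha$. The classes $\pi^{2C}x_v$ come from classes in $(\chi(\delta_0)-1)H^1(G_v,A^\flat)$. Apply Proposition \ref{doubling} to these classes, at $T_1$ and all places where $s_0$ or the adelic lift is ramified. Take for $\Omega$ the fixed field of $s_0^{-1}(V)$, and use the triples $(\gamma_0,\pm e,0)$, where $e$ runs through generators of $\g_\alpha/\pi^r$ as a group. Conditions (a) and (b) hold because $\chi(\delta_0)-1$ kills $H^1(\Gal(\Omega/K),(A^\flat)^*)$ and every equivariant pairing $A^\flat\times A^\flat\to\mu$.

Multiplying $s_0$ by the resulting cocycle gives a solution of level $M-3C+r>M$. It has an adelic lift whose components at the old ramified places and at $T_1$ are the old ones, up to conjugation by $N_{M-3C}$. Its new ramified components satisfy the special condition. Conjugation does not change the constant $M_0$ of a local condition. So by repeating this step we reach a solution $s$ of a level $M$ such that $M-r$ exceeds $j$ and all the constants $M_0$ for $v\in T_1$. It comes with a finite set $T\supset T_1$, and with local lifts lying in local conditions $\cX_v$ for $v\in T$, which are special outside $T_1$.

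\smallskip
\emph{Step 2: shrinking the dual Selmer group.} For $v\in T$, let $L_v\subset H^1(G_v,A)$ be the image of $\cZ_v$. For $v\notin T$, let it be the unramified subgroup. Let $\Sel\subset H^1(G_K,A)$ and $\Sel^*\subset H^1(G_K,A^*)$ be the Selmer group and the dual Selmer group. We shall enlarge $T$ so that
\begin{equation}\label{small}
\pi^{r-C-1}\Sel^*=0 .
\end{equation}

For $i\le r$, form $L_{v,i}$, $\Sel_i$ and $\Sel_i^*$ in the same way from $\g/\pi^i$. Since $\cZ_v$ is saturated and contains the coboundaries,
\[
\len L_{v,i}=i(\dim\cX_v-\dim\g)+\len H^0(G_v,\g/\pi^i),
\]
and $L_{v,i}$ is the preimage of $L_v$ under multiplication by $\pi^{r-i}$. Likewise $L_{v,i}^\perp$ is the preimage of $L_v^\perp$, because $L_v$ maps onto $L_{v,i}$. So the maps $\Sel_i\to\Sel[\pi^i]$ and $\Sel^*_i\to\Sel^*[\pi^i]$ have kernels and cokernels of bounded length. The Greenberg--Wiles formula \cite[8.7.9]{NSW} shows that $\len\Sel_i-\len\Sel_i^*$ differs by a bounded amount from $i\sum_{v\in T}(\dim\cX_v-\dim\g)$. The sum is non-negative by \eqref{balance}. Subtracting the formula for $i$ from that for $r$, we see that $\len\pi^i\Sel^*-\len\pi^i\Sel$ is bounded above.

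Suppose that \eqref{small} fails. Then there are $\phi\in\Sel$ and $\psi\in\Sel^*$ which are not killed by $\pi^{r-b}$, for some bounded $b$. By the properties of $C$, there is a bounded $C'$ such that the homomorphisms
\[
h\mapsto\pi^{r-C'}\ell(\phi(h)),\qquad h\mapsto\pi^{r-C'}\psi(h)|_{\g_\alpha}
\]
are non-zero on $\ker s$. Two cosets of subgroups of index at least $p\ge3$ cannot cover a group. So both expressions are non-zero at some element of $s^{-1}(\gamma_0)$. Choose a prime $w\notin T$ with $\sigma_w$ close to this element, and impose the special condition at $w$.

Let $L^{\rm ur}$ and $L_w$ be the old and the new subgroup at $w$. Put $L^-=L^{\rm ur}\cap L_w$ and $L^+=L^{\rm ur}+L_w$. We indicate in brackets which subgroup is used at $w$. By \eqref{tangent} and \eqref{cup}, the classes $\phi$ and $\psi$ show that
\[
\len\Sel(L^-)\le\len\Sel-(r-C'),\qquad\len\Sel^*(L^+)\le\len\Sel^*-(r-C').
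\]
Since $\len L^{\rm ur}/L^-=r$, the first inequality and the Greenberg--Wiles formula give $\len\Sel^*(L^-)\le\len\Sel^*+C'$. Now $\Sel^*(L_w)$ lies in $\Sel^*(L^-)$ and meets $\Sel^*$ in $\Sel^*(L^+)$. Hence
\[
\len\Sel^*(L_w)\le\len\Sel^*-r+2C'<\len\Sel^* .
\]
After finitely many such primes have been added to $T$, \eqref{small} holds.

\smallskip
\emph{Step 3: passing to the limit.} Keep $T$ fixed, and take $u=r-C-1$ in \eqref{shift}. By \eqref{small} and Poitou--Tate duality, some $x\in H^1(G_K,A)$ is congruent to $\pi^ux_v$ modulo $L_v$ for all $v$. Then $xs_0$ is a solution of level $M+1$. It is unramified outside $T$ and congruent to $s$ modulo $N_{M+1-r}$. By Lemma \ref{hensel}, at each $v\in T$ it lifts to a point of $\cX_v$ congruent to the previous local lift modulo $N_{M+1-r}$. The module $A$ and the groups $L_v$ have not changed, so we can repeat this indefinitely. The solutions converge to a lift $\rho$ with the required properties.
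\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{D}}\label{consequences}

\begin{lem}\label{smooth}
Let $v\mid p$. Every representation $U$ of $G_v$ over $E$ is a limit of representations $U_1$ over $E$, with the same determinant, such that $\Hom_{G_v}(U_1,U_1(1))=0$.
\end{lem}

\begin{proof}
We may ignore the determinant, since it can be restored by twisting by a character close to $1$. We use induction on $\dim U$. Choose a simple quotient $W$ of $U$ such that no $W(i)$ with $i>0$ is a quotient of $U$. Let $U''=U/U'$ be the largest quotient whose composition factors are among the $W(i)$ with $i\ge0$. Then $\Hom_{G_v}(U',U''(1))=0$. By local duality, $H^2(G_v,\Hom(U'',U'))=0$.

If $U'=0$, then $W$ is the only simple quotient of $U$, and it is not a factor of $U(1)$. So $U$ itself has the required property.

Otherwise, approximate $U'$ and $U''$ by representations $U_1'$ and $U_1''$ with the property. Twist $U_1'$ slightly, so that it has no factor in common with $U_1''(\pm1)$. By the Euler characteristic formula, the spaces $Z^1(G_v,\Hom(U_1'',U_1'))$ have the same dimension as $Z^1(G_v,\Hom(U'',U'))$. They therefore converge to it, as subspaces of the space of values on a finite set of generators. Thus $U$ is a limit of extensions of $U_1''$ by $U_1'$, and these have the property.
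\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The condition is necessary by Lemma \ref{necessary}. Conversely, let $(\rho_v)$ be orthogonal to $\B$. By Lemma \ref{smooth} and the local constancy of the local terms, we may assume that $H^2(G_v,\g_E)=0$ for $v\mid p$. Then $\rho_v$ is a smooth point of the generic fibre of the lifting ring with determinant $\nu$ (see \cite[\S2.3]{Kis}). Near $\rho_v$, the set $\Lift_v$ is thus a local condition of dimension $(1+[K_v:\Q_p])\dim\g$. The left side of \eqref{balance} is $[K:\Q]\dim\g$, so Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For $v\mid p$, let $\cX_v$ be a neighbourhood of $\rho_v$ in the $E$-points of its potentially semistable deformation space with multiplier $\nu$. Let $f$ be the dimension of the flag variety. By \cite[Theorem A]{BG}, $\dim\cX_v=\dim\g+[K_v:\Q_p]f$. Both sides of \eqref{balance} equal $[K:\Q]f$. Now apply Theorem \ref{main} and Lemma \ref{necessary}.
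\end{proof}

\section{Lifts to the Witt vectors}\label{witt}

Now let $G=\GL_n$ and $\cO=W(k)$. We show that the elements of $\B$ only see the abelianization of $N$. The first lemma is related to the zero product determined algebras of \cite{BGS}.

\begin{lem}\label{lie}
Let $f$ be an alternating $\F_p$-bilinear form on $\fsl_n(k)$. Suppose that $f(Y,X)=0$ whenever $X$ is nilpotent of rank one and $[Y,X]=0$. Then $f$ factors through the Lie bracket.
\end{lem}

\begin{proof}
Write $f=\sum f_{ab}$, for $0\le a,b<[k:\F_p]$, where $f_{ab}$ is $k$-valued and $f_{ab}(sY,tX)=s^{p^a}t^{p^b}f_{ab}(Y,X)$. Scaling $X$ and $Y$ shows that each $f_{ab}$ vanishes on the given pairs. Let $e_{ij}$ be the matrix units, and put $h_{ij}=e_{ii}-e_{jj}$.

Suppose that $a\ne b$. The matrix $X_t=e_{1n}-th_{1n}-t^2e_{n1}$ is nilpotent of rank one, so $f_{ab}(X_t,X_t)=0$ for all $t\in k$. This is a polynomial in $t$ whose nine exponents $ip^a+i'p^b$, with $0\le i,i'\le2$, are distinct and less than $|k|$. Hence $f_{ab}$ vanishes on this copy of $\fsl_2$, and likewise on all its conjugates. So $f_{ab}(\cdot,e_{1n})$ vanishes on $h_{1n}$, on $e_{n1}$, and on the conjugates of $e_{n1}$ by $1+e_{1i}$ and $1+e_{in}$ for $1<i<n$. Together with the centralizer of $e_{1n}$, these span $\fsl_n(k)$. The conjugates of $e_{1n}$ also span it, so $f_{ab}=0$.

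It remains to treat a $k$-bilinear alternating form $f$. For $n=2$ the bracket $\Lambda^2\fsl_2\to\fsl_2$ is an isomorphism, so let $n\ge3$. For diagonal $h$, the value $f(h,e_{ij})$ depends only on $[h,e_{ij}]$. Subtracting a form which factors through the bracket, we may assume that all $f(h,e_{ij})$ and all $f(e_{i,i+1},e_{i+1,i})$ vanish. We show that $f=0$.

If $[h,e_{ij}]=0$, conjugating the pair $(h,e_{ij})$ by $1+e_{ji}$ gives $f(h,h_{ij})=0$. As $p$ is odd, $f$ therefore vanishes on pairs of diagonal matrices. Conjugating $(e_{13},e_{23})$ by $1+te_{32}$ gives
\[
tf(e_{12},e_{23})+t^2f(e_{13},e_{32})=0 .
\]
Taking $t=\pm1$ and permuting indices, we get $f(e_{ij},e_{jl})=0$ for distinct $i,j,l$. Only the values $c_{ij}=f(e_{ij},e_{ji})$ remain. The commuting pair
\[
(1,1,1)^{\mathsf T}(1,-1,0),\qquad(1,1,1)^{\mathsf T}(0,1,-1),
\]
placed in any three coordinates, gives $c_{ij}+c_{jl}=c_{il}$. Since $c_{i,i+1}=0$, all the $c_{ij}$ vanish.
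\end{proof}

\begin{prop}\label{algebraic}
If $[a,\beta]\in\B$, then the cocycle $\beta|_N$ is a coboundary.
\end{prop}

\begin{proof}
Let $u\in N$ be conjugate under $\GL_n(W(k))$ to $1+p^me_{1n}$, and let $\lambda$ be the corresponding conjugate of the coroot. Let $g\in N$ commute with $u$. For the infinitely many primes $v$ whose Frobenius $\delta$ lies in a small subgroup of $\Delta^0$, there is a local lift
\[
\sigma_v\mapsto g\,\delta\,\lambda(\chi(\delta)^{1/2}),\qquad\tau_v\mapsto u .
\]
By \eqref{commutator}, its local term exceeds that of the unramified lifts by $\beta(u,g)-\beta(g,u)$. So this commutator is zero.

It suffices to show that no class of order $p$ in $H^2(N,\Q_p/\Z_p)$ has all these commutators zero. Such a class comes from $H^2(N,\F_p)$. The group $N$ is uniform, with Frattini quotient $\fsl_n(k)$. By \cite[Chapter V]{Laz}, $H^2(N,\F_p)$ is the space of alternating $\F_p$-bilinear forms on $\fsl_n(k)$, and the commutator of a class is computed by evaluating the form. Every pair $(Y,X)$ as in Lemma \ref{lie} lifts to a pair $(g,u)$ as above, because the centralizer of $e_{1n}$ in $\SL_n$ is smooth for odd $p$. By that lemma, the classes whose commutators vanish form a space of dimension at most $\dim_{\F_p}\fsl_n(k)$. This space contains the kernel of $H^2(N,\F_p)\to H^2(N,\Q_p/\Z_p)$. The kernel is $\Hom(N,\Q_p/\Z_p)/p$, which has exactly that dimension, as $N^{\rm ab}$ is finite. So the two spaces coincide.
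\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Clearly (2) implies (1), and (1) implies (3). Assume (3). Let $\rho_{2m}$ be the given lift, and let $\rho_v\in\Lift_v$ lift $\rho_{2m}|_{G_v}$. By Theorem \ref{A}, it suffices to show that $(\rho_v)$ is orthogonal to $\B$.

Put $\mathcal E=\Gamma\times_\Delta G_K$, an extension of $G_K$ by $N$. Since $H^3(G_K,\mu)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
\begin{equation}\label{HS}
H^2(G_K,\mu)\to\ker\bigl(H^2(\mathcal E,\mu)\to H^2(N,\mu)\bigr)\to H^1(G_K,\Hom(N,\mu))\to0 .
\end{equation}
There is a similar sequence for $\mathcal E/N_{2m}$. Its outer terms are the same, because $\fsl_n(k)$ is perfect and so $N^{\rm ab}=N/N_{2m}$. By Proposition \ref{algebraic}, the class of $\beta-c$ attached to an element of $\B$ lies in the middle term of \eqref{HS}. It is therefore inflated from $\mathcal E/N_{2m}$. Its local terms at the $\rho_v$ are then the local invariants of its pullback to $G_K$ under $\rho_{2m}$, and these add up to zero.
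\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume $n\ge2$. Take $m=1$, and let $\nu$ be the Teichm\"uller lift of $\det\bar\rho$. By \cite[Theorem 1.1]{Luo1}, each $\bar\rho|_{G_v}$ lifts to $\GL_n(W(k))$. As $p\nmid n$, we can twist the lift to have determinant $\nu$. So there is an adelic lift over $K$, and we restrict it to $K'$.

By linear disjointness, the groups $\Delta$, $\Gamma$ and $\Br_1$ are the same for $K$ and for $K'$. The two functionals on $\Br_1$ satisfy $\theta_{K'}=[K':K]\,\theta_K$. Let $\omega$ lie in the group $\B$ formed over $K'$. By Proposition \ref{algebraic}, the class attached to $\omega$ over $K$ lies in the middle term of \eqref{HS}. The last term of \eqref{HS} is killed by $p$, so $p\,\theta_K(\omega)=0$ by reciprocity. Hence $\theta_{K'}(\omega)=0$, and Theorem \ref{A} applies over $K'$.
\end{proof}

\begin{rem}
The obstruction can be non-trivial. Let $\bar\rho$ be one of the representations in \cite[Theorem 1.3]{Sca}. Then $\bar\rho\oplus1$ has local lifts to $\Z_p$ with Teichm\"uller determinant at every place, but it has no global lift modulo $p^2$. By Theorem \ref{A}, no family of local lifts is orthogonal to $\B$.
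\end{rem}

\begin{rem}
Three questions are not settled here. The first is the case $p=2$, where Lemma \ref{additive} and Proposition \ref{doubling} would have to be changed. The second is Luo's conjecture \cite[Remark 1.2]{Luo2} that semisimple representations always lift to $W(k)$; for odd $p$, Theorem \ref{B} turns it into a question about local lifts and global lifts modulo $p^2$. The third is the conjecture of \cite[Appendix A]{KL} on geometric lifts of representations which are regular at infinity but not odd. For those, the de Rham conditions do not satisfy \eqref{balance}.
\end{rem}

\end{document}
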